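# On the Robustness of Dominant-Strategy Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a seller who offers $m$ items to $n$ additive bidders with independent values. Auctions designed from data are usually only $\epsilon$-dominant-strategy incentive compatible ($\epsilon$-DSIC), meaning that a bidder can gain up to $\epsilon$ by lying. We study the revenue lost when $\epsilon$ is reduced to zero. For one bidder, and for Bayesian incentive constraints, this loss is polynomial in $\epsilon$. Whether the same holds for dominant strategies was left open. We first show that it does not: with two bidders and two items, the loss can be of order $\ln\ln(1/\epsilon)/\ln(1/\epsilon)$, even if the distribution is known. Then we prove that this order is exact for piecewise monotone marginals. Finally, we show that the same order governs the cost of designing one DSIC auction for all distributions near a given one.

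## 1 Introduction

Revenue-optimal auctions for several items rarely have a closed form. They are computed from discretized values, learned from samples, or represented by neural networks [2, 3, 4]. These methods typically return an auction in which truthful bidding is only approximately optimal. This is a serious defect, since the revenue guarantee presumes truthful bids.

The usual remedy is to transform the approximate auction into an exact one while giving up little revenue. Such transformations exist for a single bidder [5, 6] and for Bayesian incentive compatibility [8, 9, 10]. The dominant-strategy case was left open by Gonczarowski and Weinberg [2]:

> For additive bidders with independent values, can every $\epsilon$-DSIC auction be turned into a DSIC auction with a revenue loss of $\mathrm{poly}(n,m)\,\epsilon^{c}$ for some constant $c>0$?

Our upper bound resembles, and takes its notion of uniformity from, a method that Diaz, Wang, Calmon and Sankar [1] developed for privacy mechanisms. They bound the effect of a change of distribution by a Lipschitz estimate that holds for all mechanisms at once. They then reserve a margin in the constraint, so that one *uniform* mechanism serves a whole neighborhood of distributions. The cost of the margin is read from the trade-off between constraint and objective, which can be discontinuous where the constraint has no slack.

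Exact incentive compatibility is such a constraint. We reserve a margin in the supply of each item and spend it on strict incentives. The resulting uniform auction has a logarithmic loss, and we prove that no method does better.

Section 2 sets up the problem and states the main theorem. Sections 3 and 4 give the lower and upper bounds, Section 5 treats uniform auctions, and Section 6 concludes. The longer proofs are in the appendices.

### 1.1 Contributions

Throughout, let
$$\omega(\epsilon)\triangleq\frac{\ln\ln(1/\epsilon)}{\ln(1/\epsilon)},\qquad 0<\epsilon\le e^{-e}.$$

In Section 3 we answer the question above in the negative. We construct four independent values, for two bidders and two items, such that a deterministic $\epsilon$-DSIC auction earns $\Omega(\omega(\epsilon))$ more than every randomized DSIC auction. This excludes a loss of $f(n,m)\epsilon^c$ for every function $f$ and every $c>0$, whatever samples or computation are allowed.

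In Section 4 we give a transformation with loss $O(nm^2k\,\omega(\epsilon))$ when each marginal has at most $k$ breakpoints and a monotone density between them. Atoms and unbounded densities are allowed. The counterexample belongs to this class, so the dependence on $\epsilon$ is sharp.

In Section 5 we consider a seller who knows each marginal only up to a displacement $r$ of the values. For fixed $n,m,k$, the worst-case regret of the best DSIC auction is of order $\omega(r)$. Moreover, the optimal DSIC revenue has no Hölder modulus of continuity in the Wasserstein or Prokhorov distance.

### 1.2 Related Work

For one bidder, a small proportional discount on all prices removes a violation of $\epsilon$ at a cost of order $\sqrt\epsilon$. This idea is attributed to Nisan; see [5, 6] and, for the value of approximate incentives with one bidder, [7]. With several bidders the discount changes each bidder's choice, and the new choices may compete for the same item. For Bayesian constraints this is resolved by matching bidders to surrogates [8, 9, 10], which preserves incentives only on average over the other bidders.

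Gonczarowski and Weinberg [2] learn nearly optimal $\epsilon$-DSIC auctions from polynomially many samples. Brustle, Cai and Daskalakis [3] make auctions robust to Prokhorov perturbations at a polynomial cost, with an approximately DSIC output. Our results show that this approximation cannot be removed at a polynomial cost. We know of no earlier lower bound that excludes a polynomial loss for several bidders.

Several ingredients are borrowed:

- Mixing with a strictly truthful mechanism appears in [11, 12]. By itself it requires well-separated types.
- Our bidder with two values per item comes from the classical model in [13]; see also [14].
- Lemma 4 is a virtual-value bound of the kind systematized in [15].
- Lemma 5 starts from cyclic monotonicity [16].

This account of the auction literature is from memory. The proofs are self-contained and use none of the cited theorems.

### 1.3 Notation

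Bidder $i$ has a type $v_i\in[0,1]^m$, and $v_{-i}$ lists the other types. A distribution $P$ is always a product of $nm$ marginals $P_{ij}$. For measures, $\|\cdot\|_1$ is the total variation norm and $d_{\rm TV}(P,Q)=\frac12\|P-Q\|_1$.

We write $\mathcal Q_r(P)$ for the set of product distributions $Q$ such that each $Q_{ij}$ can be coupled with $P_{ij}$ so that the two values differ by at most $r$ almost surely.

## 2 Preliminaries and Problem Setup

### 2.1 Auctions

**Definition 1.** An *auction* $M=(x,p)$ assigns measurably to each profile $v$ allocation probabilities $x_{ij}(v)\ge0$, with $\sum_ix_{ij}(v)\le1$, and payments $0\le p_i(v)\le v_i\cdot x_i(v)$. The last inequality is *individual rationality*. The auction is *$\epsilon$-DSIC* if, for all $i$, $v$ and $v_i'$,
$$v_i\cdot x_i(v)-p_i(v)\ \ge\ v_i\cdot x_i(v_i',v_{-i})-p_i(v_i',v_{-i})-\epsilon .$$
It is *DSIC* if this holds with $\epsilon=0$.

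For fixed $v_{-i}$, the allocation–price pairs that bidder $i$ can obtain form her *menu*. Let $\mathsf R(P,M)\triangleq\int\sum_ip_i\,dP$ be the revenue. Since $0\le\sum_ip_i\le m$, we have the following analogue of the Lipschitz estimates in [1].

**Lemma 1.** For every auction $M$ and all finite measures $P,Q$,
$$|\mathsf R(P,M)-\mathsf R(Q,M)|\le m\|P-Q\|_1 .$$

The next lemma lets us define auctions on the support only.

**Lemma 2.** An $\epsilon$-DSIC auction with finite menus, defined on a product $T_1\times\dots\times T_n$ of closed sets of types, extends to an $\epsilon$-DSIC auction on all types.

*Proof.* If only bidder $i$ reports outside her set, give her the best option of her menu, or nothing if she prefers that, and give the others nothing. If two or more bidders report outside their sets, sell nothing. Each bidder now faces either her old menu with the empty option added, or the empty option alone. ∎

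### 2.2 Problem Setup

**Definition 2.** The *revenue–incentive function* of $P$ is
$$\mathsf{Rev}(P;\epsilon)\triangleq\sup\{\mathsf R(P,M): M\text{ is }\epsilon\text{-DSIC}\}.$$

The least loss that a transformation can guarantee for $P$ is $\mathsf{Rev}(P;\epsilon)-\mathsf{Rev}(P;0)$.

**Definition 3.** We write $P\in\mathcal P_k$ if, for each $(i,j)$, there is a set $Z_{ij}\supseteq\{0,1\}$ of at most $k$ *breakpoints* such that $P_{ij}$ has a monotone density on each component of $[0,1]\setminus Z_{ij}$. Atoms at the breakpoints are allowed.

The following theorem summarizes Theorems 2 and 3.

**Theorem 1.** Let $n,m\ge2$ and $k\ge5$. For all $\epsilon$ below an absolute constant,
$$\frac{\omega(\epsilon)}{9000}\ \le\ \sup_{P\in\mathcal P_k}\big[\mathsf{Rev}(P;\epsilon)-\mathsf{Rev}(P;0)\big]\ \le\ 150\,nm^2k\,\omega(\epsilon).$$

## 3 Discrepancy Between Approximate and Exact Incentives

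It suffices to take $n=m=2$, since further bidders and items can be given value zero. In this section values lie in $[0,3]$, and we rescale at the end.

### 3.1 The Instance

Set
$$\eta\triangleq\frac{\omega(\epsilon)}{60},\qquad L\triangleq\ln\frac\eta\epsilon,\qquad q\triangleq\frac6{25},\qquad\mu\triangleq\frac1{50}.$$
We take $\epsilon$ small enough that $L\ge e^2$, which also gives $\epsilon\le\eta/30$. Since $\ln L/L$ decreases for $L\ge e$ and $L\le\ln(1/\epsilon)$,
$$\eta\le\frac{\ln L}{60L}.\tag{1}$$

Bidder $B$ has two independent values, each uniform on $\{\mathsf l,\mathsf h\}=\{3/2,5/2\}$.

Bidder $A$ values item $j$ at $v_j=1+\eta/2-\delta_j$. The *deficits* $\delta_1,\delta_2$ are independent, and each has

- mass $q$ at $0$ and mass $q$ at $\epsilon$;
- density $\mu/(Lt)$ on $\epsilon<t<\eta$, of total mass $\mu$;
- mass $1/2$ at $\eta$.

Call this distribution $P$. For $\alpha\in\{0,\epsilon\}^2$, let $P^\alpha$ be obtained by merging the first two atoms of $\delta_j$ at $\alpha_j$. Then $P^\alpha\in\mathcal Q_\epsilon(P)$, and $P$ is the average of the four $P^\alpha$.

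The seller has two ways to sell to $B$: each item at $5/2$, or the bundle at $4$. They earn the same if unsold items are worth $1$. Thus separate prices are slightly better when both deficits are small, and the bundle is slightly better when one deficit equals $\eta$. Let
$$V\triangleq\tfrac14\big[14-\eta+4q^2(\eta-2\epsilon)\big].$$

**Lemma 3.** A deterministic $\epsilon$-DSIC auction earns $V$ under $P$. Moreover, $\mathsf{Rev}(P^\alpha;0)\ge V$ for each $\alpha$.

*Proof.* See Appendix A.1. ∎

### 3.2 Exact Auctions

Fix a DSIC auction $M$, and name $A$'s allocation as follows:

- when $B$ has type $\mathsf{lh}$, she receives $z_1(\delta)$ of item 1 and $s_1(\delta)$ of item 2;
- when $B$ has type $\mathsf{hl}$, she receives $z_2(\delta)$ of item 2 and $s_2(\delta)$ of item 1.

Define
$$\Delta\triangleq|z_1-z_2|,\qquad \Pi\triangleq\mathbb E[s_1+s_2+\Delta],\qquad F(t)\triangleq(z_1+z_2)(t,0)+(z_1+z_2)(0,t).$$
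Both ways of selling to $B$ have $\Pi=0$. The next lemma shows that a departure from them costs a constant times $\Pi$. It also shows that reaching $V$ requires $F$ to fall between $\epsilon$ and $\eta$.

**Lemma 4.** Every DSIC auction satisfies
$$4\,\mathsf R(P,M)\le14-\eta+\Big(\frac14-2q^2\Big)\eta+\frac{q^2\eta}2\big(F(\epsilon)-F(\eta)\big)-\Big(\frac12-\eta\Big)\Pi .$$

*Proof.* See Appendix A.2. ∎

Suppose that $\Pi=0$. Then the same quantity $z_1=z_2$ is $A$'s share of item 1 in one menu and of item 2 in another. Exact incentives force it to be a threshold rule in each deficit separately, so it can be exceptional only at a corner of the support. The next lemma quantifies this rigidity.

**Lemma 5.** Every DSIC auction satisfies
$$\frac{q^2}2\big(F(\epsilon)-F(\eta)\big)\le\frac{29L}{\ln L}\,\Pi .$$

*Proof.* See Appendix A.3. ∎

**Theorem 2.** For this instance, $\mathsf{Rev}(P;0)\le V-\omega(\epsilon)/3000$, while $\mathsf{Rev}(P;\epsilon)\ge V$.

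*Proof.* Insert Lemma 5 into Lemma 4. By (1), the coefficient of $\Pi$ is at most $30\eta L/\ln L-1/2\le0$. Hence
$$4\big(V-\mathsf{Rev}(P;0)\big)\ge\Big(6q^2-\frac14\Big)\eta-8q^2\epsilon\ge0.08\,\eta,$$
where we used $\epsilon\le\eta/30$. The second claim is Lemma 3. ∎

Dividing all values and payments by 3 gives a distribution in $\mathcal P_5$ and proves the lower bound in Theorem 1.

**Remark 1.** The bound on $\mathsf{Rev}(P;0)$ uses only incentive constraints and individual rationality on the support of $P$. It therefore holds even if negative payments are allowed.

**Remark 2.** The density is not essential. A distribution with $O(\ln(1/\epsilon))$ atoms gives a gap of order $1/\ln(1/\epsilon)$; see Appendix A.4.

## 4 From Approximate to Exact Incentives

We prove the upper bound in a form that holds for a whole neighborhood of $P$.

**Theorem 3.** Let $P\in\mathcal P_k$, let $0<\epsilon\le e^{-e}$, and let $M$ be $\epsilon$-DSIC. There is a DSIC auction $M'$ such that, for every $Q\in\mathcal Q_\epsilon(P)$,
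$$\mathsf R(Q,M')\ge\mathsf R(P,M)-150\,nm^2k\,\omega(\epsilon).$$

The auction $M'$ runs $M$ on random surrogates of the reports, adds a strictly truthful component, and lets each bidder choose freely. The main task is to show that the free choices are jointly feasible.

### 4.1 The Construction

From now on, let
$$L\triangleq\ln(1/\epsilon),\qquad\theta\triangleq1/L,\qquad R\triangleq L^{24},\qquad N\triangleq\lfloor L/\ln R\rfloor .$$
If $N<2nmk$, then $m\le48\,nm^2k\,\omega(\epsilon)$, and selling nothing proves Theorem 3. We therefore assume $N\ge2nmk$. This gives $L\ge96$ and $nmk\le L$.

**Choice of scale.** Let $d_{ij}(v)$ be the distance from $v$ to $Z_{ij}$. The $N$ intervals $(\epsilon R^a,\epsilon R^{a+1}]$, $0\le a<N$, are disjoint. At most $N/2$ of them contain the distance between two consecutive breakpoints of some marginal. Among the others there is one, say $(w,Rw]$, with
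$$\sum_{i,j}P_{ij}(w<d_{ij}\le Rw)\le\frac{2nm}N.\tag{2}$$
Note that $\epsilon\le w\le1/R$.

**Blocks.** Fix a coordinate $(i,j)$. It has two kinds of blocks.

A *cluster* is a component of $\{d_{ij}\le w\}$ with positive mass. It has length at most $2kw$, and we choose one of its breakpoints as its representative. By the choice of $w$, distinct representatives are more than $Rw$ apart.

For the second kind, cut each component of $[0,1]\setminus Z_{ij}$ at its midpoint, and repeatedly halve the pieces next to its endpoints. This gives intervals $J$ on which $|J|\le d_{ij}\le2|J|$. Keep those with $|J|\ge Rw/2$; they cover $\{d_{ij}>Rw\}$. Removing a length $\theta|J|$ from each end of $J$ leaves a closed *smooth block*.

Distinct blocks are more than $2\epsilon$ apart.

**Labels and surrogates.** A value is *good* if it lies within $\epsilon$ of a block. Its *label* $y$ and random *surrogate* $W$ are defined as follows.

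- For a cluster, $y$ is the representative, and $W$ is drawn from $P_{ij}$ conditioned on the cluster. We put $\sigma(y)=0$.
- For a smooth block in $J$, $y$ is the nearest point of the block, and $W$ is uniform on $[y-\sigma(y),y+\sigma(y)]$, where $\sigma(y)=\theta^6|J|$.

Surrogates are independent across coordinates. A report is good if all its values are good. Let $\mathcal Y_i$ be the compact set of label vectors of bidder $i$.

**The margin.** Put $\lambda_{ij}=\max\{d_{ij},w\}$, and define $g_{ij}$ by
$$g_{ij}(0)=g_{ij}'(0)=0,\qquad g_{ij}''=\frac1{4kL\lambda_{ij}} .$$
Since $\int_0^1 dv/\lambda_{ij}\le2k(1+L)\le4kL$, we have $0\le g_{ij}'\le1$. Let $G_i(y)=\sum_jg_{ij}(y_j)$.

**Menus.** If some report other than that of bidder $i$ is not good, she is offered only the empty option. Otherwise, let $W_{-i}$ be the surrogates of the others. For $y\in\mathcal Y_i$ with surrogate $W$, put
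$$X(y)=\mathbb E\,x_i(W,W_{-i}),\qquad\pi(y)=\mathbb E\big[p_i(W,W_{-i})-(W-y)\cdot x_i(W,W_{-i})\big].$$
Her menu contains the empty option and, for each $y\in\mathcal Y_i$, an option with
$$\begin{aligned}\text{allocation}\quad&(1-2\theta)X(y)+\tfrac\theta n\nabla G_i(y),\\ \text{price}\quad&(1-2\theta)\pi(y)+\tfrac\theta n\big(y\cdot\nabla G_i(y)-G_i(y)\big)-\theta^2 .\end{aligned}\tag{3}$$
She receives her favorite option. One exists because (3) is continuous in $y$, and ties are broken lexicographically.

Finally, we raise all prices in the menu, including that of the empty option, by the utility that type $0$ obtains from it. This amount is nonnegative and changes no choice. It makes all payments nonnegative and preserves individual rationality. The result is $M'$.

### 4.2 Properties of the Construction

Let $\tilde P$ be the subprobability law of the surrogate profile when $v\sim P$ is restricted to the event that every value lies in a block.

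**Lemma 6.** $\|\tilde P-P\|_1\le2nm/N+48\,nm\theta$.

*Proof.* See Appendix B.1. ∎

**Lemma 7.** Suppose that all reports are good, and let bidder $i$ have label $y$. Her favorite option is indexed by some $y^*\in\mathcal Y_i$, and the surrogate laws of $y$ and $y^*$ are within $\theta^2$ in $d_{\rm TV}$.

*Proof.* See Appendix B.2. ∎

Lemma 7 gives feasibility. Lemmas 1 and 6 then give the revenue guarantee. The proof of Theorem 3 is completed in Appendix B.3.

## 5 Uniform Auctions

Following [1], we ask for one auction that serves every distribution near an estimate $P$.

**Definition 4.** The *cost of uniformity* at radius $r$ is
$$\Lambda(P;r)\triangleq\inf_{M\ \rm DSIC}\ \sup_{Q\in\mathcal Q_r(P)}\big[\mathsf{Rev}(Q;0)-\mathsf R(Q,M)\big].$$

**Theorem 4.**

(i) If $P\in\mathcal P_k$ and $0<3mr\le e^{-e}$, then $\Lambda(P;r)\le151\,nm^2k\,\omega(3mr)$.

(ii) For $n,m\ge2$ and all small $r$, there are $P\in\mathcal P_5$ and $Q\in\mathcal Q_r(P)$ such that
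$$\Lambda(P;r)\ge\frac{\omega(r)}{9000}\qquad\text{and}\qquad\mathsf{Rev}(Q;0)-\mathsf{Rev}(P;0)\ge\frac{\omega(r)}{9000}.$$

*Proof.* See Appendix C. ∎

**Remark 3.** The distributions $P$ and $Q$ in (ii) are $O(r)$ apart in the Prokhorov distance and in every Wasserstein distance. Thus the optimal DSIC revenue is not Hölder continuous in these metrics, although Lemma 1 makes it Lipschitz in total variation.

## 6 Concluding Remarks

We showed that approximate dominant-strategy incentives cannot be made exact at a polynomial cost, already for two bidders and two items. For piecewise monotone marginals the cost has order $\ln\ln(1/\epsilon)/\ln(1/\epsilon)$. Both bounds reflect the same count. There are about $\ln(1/\epsilon)$ scales between $\epsilon$ and $1$, and an exact auction gives up the types on about $\ln\ln(1/\epsilon)$ consecutive scales.

Two questions are not settled here. First, our upper bound does not cover arbitrary marginals, such as singular continuous ones, for which the loss might be larger. Second, we do not determine whether nearly optimal DSIC auctions can be learned from polynomially many samples. Theorem 1 shows only that this cannot be done through a general polynomial-loss repair of approximate auctions.

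## Appendix A: Proofs from Section 3

### A.1 Lemma 3

By Lemma 2, it suffices to define the auction on the support. Let $z=1$ if $\delta_1,\delta_2\le\epsilon$, and $z=0$ otherwise.

If $z=1$, offer $B$ each item at $5/2$. If $z=0$, offer her the bundle at $4$. She buys when indifferent. Her menu does not depend on her report, so she is exactly truthful.

If $B$ has type $\mathsf{ll}$, then $A$ receives both items for $2-\eta$, her lowest bundle value. If $z=1$ and $B$ has type $\mathsf{lh}$ or $\mathsf{hl}$, then $A$ receives the unsold item for $1+\eta/2-\epsilon$. Otherwise $A$ receives nothing. The auction is individually rational, and $A$ gains at most $\epsilon$ by lying.

Summed over the four types of $B$, the payments are
$$14-\eta+z(\eta-2\epsilon).$$
Since $z=1$ with probability $4q^2$, the revenue is $V$.

For $P^\alpha$, use the same auction with $z=\mathbf 1\{\delta=\alpha\}$, and charge $A$ the price $1+\eta/2-\alpha_j$ for a single item $j$. This is her highest value for that item, so she gains nothing by lying. The auction is DSIC and earns at least $V$. ∎

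### A.2 Lemma 4

**Bidder $B$.** Fix $\delta$. Let $y(\cdot)$ and $u(\cdot)$ be the allocation and utility of $B$. Since $\mathsf h-\mathsf l=1$, incentive compatibility and individual rationality give
$$u(\mathsf{ll})\ge0,\quad u(\mathsf{lh})\ge y_2(\mathsf{ll}),\quad u(\mathsf{hl})\ge y_1(\mathsf{ll}),\quad u(\mathsf{hh})\ge\max\{y_1(\mathsf{lh}),y_2(\mathsf{hl})\}.$$
Hence the sum of her four payments is at most
$$\begin{aligned}&\tfrac12\|y(\mathsf{ll})\|_1+\tfrac52\|y(\mathsf{hh})\|_1+\tfrac52\big(y_2(\mathsf{lh})+y_1(\mathsf{hl})\big)\\&\qquad+\tfrac32\big(y_1(\mathsf{lh})+y_2(\mathsf{hl})\big)-\max\{y_1(\mathsf{lh}),y_2(\mathsf{hl})\}.\end{aligned}$$
This is increasing in every coordinate of $y$, so we may replace each by one minus the share of $A$. Write $x^{\mathsf{ll}}$ and $x^{\mathsf{hh}}$ for the allocations of $A$ against these two types. The bound becomes
$$\Big[1-\tfrac12\|x^{\mathsf{ll}}\|_1\Big]+\Big[5-\tfrac52\|x^{\mathsf{hh}}\|_1\Big]+7-\tfrac52(s_1+s_2)-z_1-z_2-\tfrac12\Delta.\tag{4}$$

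**Bidder $A$.** Put $\kappa=\eta-\mathbb E\delta_1$. Since $\eta/2\le\mathbb E\delta_1\le\eta/2+\mu\eta+q\epsilon$, we have $0.45\eta\le\kappa\le0.5\eta$.

Against $\mathsf{hh}$, the payment of $A$ is at most $\frac52\|x^{\mathsf{hh}}\|_1$. Together with the second bracket of (4), this gives at most $5$.

Against $\mathsf{ll}$, she can report $\delta=(\eta,\eta)$, so her expected utility is at least $\kappa\|x^{\mathsf{ll}}(\eta,\eta)\|_1$. Her payment and the first bracket of (4) therefore have expected sum at most
$$1+\mathbb E\sum_j\big(v_j-\tfrac12\big)x_j^{\mathsf{ll}}-\kappa\|x^{\mathsf{ll}}(\eta,\eta)\|_1 .$$
The type $(\eta,\eta)$ has probability $1/4$, and $\frac14(\frac12-\frac\eta2)\ge\kappa$. Thus this expression is largest when $x^{\mathsf{ll}}\equiv(1,1)$, where it equals $2-\eta$.

Against $\mathsf{lh}$, she can report $(\eta,\delta_2)$, so her utility is at least $(\eta-\delta_1)z_1(\eta,\delta_2)$. By independence, this has mean $2\kappa\,\mathbb E[z_1\mathbf 1\{\delta_1=\eta\}]$. Her expected payment is therefore at most
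$$\mathbb E\big[(v_1-2\kappa\mathbf 1\{\delta_1=\eta\})z_1+v_2s_1\big].$$
The case $\mathsf{hl}$ is symmetric.

**The sum.** Let $\phi_j=\eta/2-\delta_j-2\kappa\mathbf 1\{\delta_j=\eta\}$. Adding these bounds and using $v_j\le3/2$,
$$4\,\mathsf R(P,M)\le14-\eta+\mathbb E[\phi_1z_1+\phi_2z_2]-\mathbb E[s_1+s_2]-\tfrac12\mathbb E\Delta.\tag{5}$$
We have $-1.5\eta\le\phi_j\le\eta/2$. With $\bar\phi=(\phi_1+\phi_2)/2$, it follows that
$$\phi_1z_1+\phi_2z_2\le\bar\phi\,(z_1+z_2)+\eta\Delta .$$

The event $\{\delta_1,\delta_2<\eta\}$ has probability $1/4$, and $\bar\phi\le\eta/2$ on it. On this event we bound $z_1+z_2$ by $2$, except at $(\epsilon,0)$ and $(0,\epsilon)$, which have mass $q^2$ each.

Off this event some $\phi_j\le-1.4\eta$, so $\bar\phi\le-0.45\eta\le-q\eta$. There we keep only the points $(\eta,0)$ and $(0,\eta)$, which have mass $q/2$ each. Therefore
$$\mathbb E[\bar\phi\,(z_1+z_2)]\le\Big(\frac14-2q^2\Big)\eta+\frac{q^2\eta}2\big(F(\epsilon)-F(\eta)\big).$$
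Substituting into (5) proves the lemma. ∎

### A.3 Lemma 5

Let $U(\delta)$ be the utility of $A$ against $\mathsf{lh}$. For $t\in[\epsilon,\eta]$, put
$$\gamma(t)=U(0,0)-U(0,t),\qquad h_1(t)=\gamma(t)-t\,s_1(0,t).$$
The constraints between $(0,0)$ and $(0,t)$ give $t\,s_1(0,t)\le\gamma(t)\le t\,s_1(0,0)$. The constraints between $(0,t)$ and $(0,t')$ show that $\gamma$ is Lipschitz, with $\gamma'(t)=s_1(0,t)$ almost everywhere. Thus $(\gamma/t)'=-h_1/t^2$, and
$$0\le h_1(t)\le t\,s_1(0,0),\qquad\int_\epsilon^\eta\frac{h_1(t)}{t^2}\,dt\le\frac{\gamma(\epsilon)}\epsilon\le s_1(0,0).$$

For $t,t'\in[\epsilon,\eta]$, two further constraints read
$$U(0,0)\ge U(t,0)+t\,z_1(t,0),\qquad U(t,0)\ge U(0,t')-t\,z_1(0,t')+t's_1(0,t').$$
Adding them yields
$$z_1(t,0)\le z_1(0,t')+h_1(t')/t .$$
The menu against $\mathsf{hl}$ gives the symmetric statements, with a function $h_2$.

Define
$$a(t)=z_1(t,0)+z_2(0,t),\qquad b(t)=z_1(0,t)+z_2(t,0),\qquad e(t)=\Delta(t,0)+\Delta(0,t),$$
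and let $h=h_1+h_2$ and $S=s_1(0,0)+s_2(0,0)$. Then $F=a+b$ and $|a-b|\le e$. We have shown that
$$a(t)\le b(t')+\frac{h(t')}t,\qquad0\le h(t)\le tS,\qquad\int_\epsilon^\eta\frac{h(t)}{t^2}\,dt\le S.\tag{6}$$

Let $K=\sqrt L$, so that $1\le\ln K\le L$. Taking $t=\max\{\epsilon,t'/K\}$ in (6) gives
$$a(\max\{\epsilon,t'/K\})\le a(t')+e(t')+Kh(t')/t'.$$
Integrate against $dt'/t'$ over $[\epsilon,\eta]$. The integrals of $a$ over $[\epsilon,\eta/K]$ cancel, leaving
$$a(\epsilon)\ln K\le\int_{\eta/K}^\eta a(t)\frac{dt}t+\int_\epsilon^\eta e(t)\frac{dt}t+KS .$$
For $t\ge\eta/K$, (6) with $t'=\eta$ gives $a(t)\le b(\eta)+KS$. Hence
$$a(\epsilon)-b(\eta)\le2\sqrt L\,S+\frac2{\ln L}\int_\epsilon^\eta e(t)\frac{dt}t.\tag{7}$$

The masses that $P$ places on the two axes give
$$S\le\frac\Pi{q^2},\qquad e(\epsilon)+e(\eta)\le\frac\Pi{q^2},\qquad\int_\epsilon^\eta e(t)\frac{dt}t\le\frac{L\,\Pi}{\mu q}.$$
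Also, $F(\epsilon)-F(\eta)\le2(a(\epsilon)-b(\eta))+e(\epsilon)+e(\eta)$. Since $2q/\mu=24$ and $\sqrt L\le L/\ln L$, we conclude that
$$\frac{q^2}2\big(F(\epsilon)-F(\eta)\big)\le\Big(2\sqrt L+\frac{24L}{\ln L}+\frac12\Big)\Pi\le\frac{29L}{\ln L}\,\Pi.\qquad∎$$

### A.4 Remark 2

For a large integer $\ell$ and a small absolute constant $c>0$, take $\eta=c/\ell$, $\epsilon=2^{-\ell}\eta$ and $t_i=2^i\epsilon$. Spread the mass $\mu$ equally over $t_1,\dots,t_{\ell-1}$.

Lemmas 3 and 4 are unchanged, and the first two inequalities of (6) still hold on the support. They give $a(t_i)\le b(t_{i+1})+2S$. Summing over $i$,
$$a(\epsilon)-b(\eta)\le2\ell S+\sum_{i=1}^{\ell-1}e(t_i)=O(\ell\,\Pi).$$
For small $c$, the coefficient of $\Pi$ in Lemma 4 is again nonpositive. The gap is thus at least $\eta/50=\Omega(1/\ln(1/\epsilon))$. ∎

## Appendix B: Proofs from Section 4

### B.1 Lemma 6

Fix a coordinate, with density $f$ away from its breakpoints. Extend each interval $J$ by $|J|/2$ on both sides to obtain $J^*$, which stays in the same component. By monotonicity,
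$$|J|\sup_Jf\le2P_{ij}(J^*).$$
If $v\in J^*$, then $2d_{ij}(v)/5\le|J|\le2d_{ij}(v)$. This allows at most three lengths, with two intervals of each. So each point lies in at most six sets $J^*$, and
$$\sum_J|J|\sup_Jf\le12 .$$

Trimming the intervals therefore removes mass at most $24\theta$. On a smooth block $I\subset J$, the function $f\mathbf 1_I$ has variation at most $2\sup_Jf$. Adding the noise changes it by at most $2\theta^6|J|\sup_Jf$ in $L^1$, for a total of at most $24\theta^6$. On clusters, the surrogate has exactly the original law. Thus
$$\|\tilde P_{ij}-P_{ij}\|_1\le P_{ij}(w<d_{ij}\le Rw)+48\theta .$$
The distance between products of subprobability measures is at most the sum of the distances between their factors. The claim follows from (2). ∎

### B.2 Lemma 7

We work with the prices (3), before the final shift. Fix bidder $i$, with type $v$ and label $y$, and drop the index $i$. Note that $\|v-y\|_1\le3mkw$.

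**The smoothed auction.** Let $(\bar x,\bar p)$ be the average of $(x_i,p_i)$ over $W_{-i}$. This menu is $\epsilon$-incentive compatible and individually rational.

Take $y'\in\mathcal Y_i$, and let $C$ be the set of coordinates in which $y$ and $y'$ lie in different blocks. Couple their surrogates so that $W_j-y_j=W_j'-y_j'$ for $j\notin C$. Then
$$y\cdot X(y)-\pi(y)=\mathbb E[W\cdot\bar x(W)-\bar p(W)]\ge0,$$
and
$$\begin{aligned}y\cdot X(y')-\pi(y')&=\mathbb E[W\cdot\bar x(W')-\bar p(W')]+\mathbb E\big[((W'-y')-(W-y))\cdot\bar x(W')\big]\\&\le y\cdot X(y)-\pi(y)+\epsilon+4mkw+\sum_{j\in C}\big(\sigma(y_j)+\sigma(y_j')\big).\end{aligned}\tag{8}$$
The option $y$ gives type $v$ a utility of at least $\theta^2-3mkw>0$. Hence her favorite is not the empty option.

**The margin.** Let $D_j=|y_j-y_j'|$. In the terms of (3) that involve $G$, type $y$ loses $\sum_j\beta_j$ by choosing $y'$ instead of $y$, where
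$$\beta_j=\frac\theta n\big[g_j(y_j)-g_j(y_j')-g_j'(y_j')(y_j-y_j')\big]\ge\frac{\theta^3D_j^2}{8(\lambda_j(y_j)+D_j)}.\tag{9}$$
The inequality uses Taylor's formula, the fact that $\lambda_j$ is 1-Lipschitz, and $nk\le L$.

Let $j\in C$. If either label lies in a smooth block inside $J$, then $D_j\ge\theta|J|$. If both are representatives, then $D_j>Rw$. In all cases,
$$D_j\ge\tfrac12\theta Rw,\qquad D_j\ge\tfrac12\theta\lambda_j(y_j),\qquad\sigma(y_j)+\sigma(y_j')\le2\theta^5D_j .$$
By (9) and $L\ge96$, it follows that
$$\beta_j\ge\frac{\theta^4D_j}{24}\ge\frac{\theta^5Rw}{48}\qquad\text{and}\qquad\sigma(y_j)+\sigma(y_j')\le\frac{\beta_j}2.\tag{10}$$

**The favorite option.** By (8) and (10), type $y$ prefers option $y$ to option $y'$ by at least $\frac12\sum_j\beta_j-5mkw$. Replacing type $y$ by type $v$ changes this comparison by at most $3mkw$. For the favorite $y'=y^*$, we obtain
$$\sum_j\beta_j\le16mkw\le16w/\theta .$$
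Since $R=\theta^{-24}$, (10) forces $C=\emptyset$.

Hence $y^*$ and $y$ agree in every cluster coordinate. In a smooth coordinate, $\lambda_j(y_j)+D_j\le3|J|$ and $|J|\ge Rw/2$, so (9) gives
$$\Big(\frac{D_j}{|J|}\Big)^2\le\frac{768}{\theta^4R}=768\,\theta^{20}.$$
The two surrogates in this coordinate are within $D_j/(2\theta^6|J|)\le14\theta^4$ in $d_{\rm TV}$. Summing over at most $m\le1/\theta$ coordinates gives $14\theta^3\le\theta^2$. ∎

### B.3 Theorem 3

Each bidder receives her favorite option from a menu that depends only on the others. Thus $M'$ is DSIC, provided it is feasible.

**Feasibility.** If some report is not good, at most one bidder has a nonempty option, and her shares are at most $1$.

Suppose that all reports are good. The vectors $X(y)$ at the bidders' own labels are an average of feasible allocations. By Lemma 7, replacing each label by the favorite changes each share by at most $\theta^2$. The total allocation of any item is therefore at most
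$$(1-2\theta)(1+n\theta^2)+\theta\le1 .$$

**Revenue.** Suppose again that all reports are good, and let $W$ be the surrogate profile of their labels. We use four facts:

- $y\cdot\nabla G_i(y)-G_i(y)\ge0$, by convexity;
- $0\le p_i\le m$, so by Lemma 7 the favorite changes the mean of $p_i$ by at most $m\theta^2$;
- a bidder's surrogate is within $\theta^5$ of its label in $\ell_1$;
- the final shift only raises prices.

By (3), the total payment is at least
$$(1-2\theta)\,\mathbb E\sum_ip_i(W)-n(m\theta^2+\theta^5+\theta^2)\ \ge\ \mathbb E\sum_ip_i(W)-5m\theta .$$

Now let $Q\in\mathcal Q_\epsilon(P)$, and couple $v\sim P$ with $v'\sim Q$ so that all values differ by at most $\epsilon$. If every value of $v$ lies in a block, then $v'$ is good. The labels of $v$ and $v'$ agree in cluster coordinates and differ by at most $\epsilon\le w$ in smooth ones. Their surrogate profiles are thus within $nm/(\theta^6R)\le\theta$ in $d_{\rm TV}$.

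Payments are nonnegative at all other profiles. Therefore, by Lemmas 1 and 6,
$$\mathsf R(Q,M')\ge\mathsf R(\tilde P,M)-6m\theta\ge\mathsf R(P,M)-\frac{2nm^2}N-48nm^2\theta-6m\theta .$$
Since $1/N\le48\,\omega(\epsilon)$ and $\theta\le\omega(\epsilon)$, the loss is at most $150\,nm^2\omega(\epsilon)$. ∎

## Appendix C: Proofs from Section 5

### C.1 Theorem 4

(i) Let $Q\in\mathcal Q_r(P)$, and let $M$ be DSIC. Using the couplings, replace each reported value independently by a value within distance $r$, so that $P$ is mapped to $Q$. On a $P$-null set, leave the value unchanged. Run $M$ on the new values and charge $\max\{p_i-mr,0\}$.

The replacement changes the value of any allocation by at most $mr$, and the discount changes any price by at most $mr$. The new auction is therefore individually rational and $3mr$-DSIC. Under $P$ it earns at least $\mathsf R(Q,M)-nmr$. Hence
$$\mathsf{Rev}(Q;0)\le\mathsf{Rev}(P;3mr)+nmr .$$
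Apply Theorem 3, with $\epsilon=3mr$, to auctions whose revenue approaches $\mathsf{Rev}(P;3mr)$. Since $3mr\le\omega(3mr)$, the claim follows.

(ii) Take the instance of Section 3 with $\epsilon=r$. By Lemma 3 and Theorem 2, for each $\alpha$,
$$\mathsf{Rev}(P^\alpha;0)\ge\mathsf{Rev}(P;0)+\omega(r)/3000 .$$
Revenue is linear in the distribution, so every DSIC auction satisfies
$$\frac14\sum_\alpha\mathsf R(P^\alpha,M)=\mathsf R(P,M)\le\mathsf{Rev}(P;0).$$
It therefore has regret at least $\omega(r)/3000$ under one of the $P^\alpha$. Dividing values and payments by 3 proves both claims. ∎
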